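\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\bS{\mathbb{S}}
\newcommand\cP{\mathcal{P}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cC{\mathcal{C}}
\newcommand\bA{\mathbf{A}}
\newcommand\bT{\mathbf{T}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand{\ud}{\,\mathrm{d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[The critical nonlinear Stein--Tomas estimate]{A bilinear identity and the Stein--Tomas estimate for the critical nonlinear Helmholtz equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

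\begin{document}

\begin{abstract}
We prove that the endpoint Stein--Tomas estimate persists for arbitrarily large solutions of the defocusing nonlinear Helmholtz equation at the critical power. The result covers complex solutions in dimensions two and three, and real solutions in every dimension. In particular, a solution of the Ginzburg--Landau equation in $\R^3$ with finite Agmon--H\"ormander norm lies in $L^4$ and has incoming and outgoing far fields, and every function in $L^2(\bS^2)$ is the incoming far field of such a solution. The proof combines a nonlinear bilinear identity, modelled on the $(n-2)$-plane transform, with the scattering theory of mass-critical Schr\"odinger systems.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$ and let $\mathrm{d}\sigma$ be surface measure on $\bS^{n-1}$. The Fourier extension operator
$$
Eg(x):=\int_{\bS^{n-1}}e^{ix\cdot\xi}g(\xi)\ud\sigma(\xi)
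$$
maps $L^2(\bS^{n-1})$ onto the space of those solutions of $\Delta u+u=0$ whose \textit{power}
$$
\cP(u):=\limsup_{R\to\infty}\frac1R\int_{B(0,R)}|u|^2
$$
is finite, and $\cP(Eg)=2(2\pi)^{n-1}\|g\|_2^2$; see \cite{AH}. The Stein--Tomas theorem is therefore an \textit{a priori} bound for the Helmholtz equation:
\begin{equation}\label{ST}
\|u\|_{L^q(\R^n)}\leq C\,\cP(u)^{1/2},\qquad q:=\frac{2(n+1)}{n-1}.
\end{equation}
This paper establishes a counterpart of \eqref{ST} for large solutions $u\in C^2(\R^n;\C)$ of
\begin{equation}\label{NLH}
\Delta u+u=\cN(u),\qquad \cN(u):=|u|^{p-1}u.
\end{equation}
The case of interest is
$$
p=p_*:=q-1=\frac{n+3}{n-1},
$$
for which $\cN$ maps $L^q$ exactly into its dual. This is the quintic equation in $\R^2$ and the Ginzburg--Landau equation $\Delta u+(1-|u|^2)u=0$ in $\R^3$. The power $p_*$ is critical in the following sense. A Knapp example, of width $\lambda$, length $\lambda^2$ and amplitude $\lambda^{-(n-1)/2}$, feels the nonlinearity with a strength that does not depend on $\lambda$. Thus a solution may be uniformly small and still far from linear.

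\subsection{Bilinear identities and earlier work}

The interaction Morawetz estimates \cite{CKSTT,CGT,PV} are a basic tool in the study of large solutions of nonlinear Schr\"odinger equations. Planchon and Vega \cite{PV} derived them from a bilinear identity for the Radon transform of $|u|^2$. Beltran and Vega \cite{BV} found related identities for the $(n-2)$-plane transform of $|Eg|^2$, which for $n=3$ give \eqref{ST}. Their proof uses Plancherel's theorem, and they raised the problem of finding arguments by integration by parts which would extend to nonlinear equations.

For the cubic case of \eqref{NLH} and $n=3,4$, Guti\'errez \cite{Gu} used restriction theory to construct a solution close to each small wave $Eg$. Gell-Redman, Hassell, Shapiro and Zhang \cite{GHSZ} obtained asymptotic expansions for small regular data and general nonlinearities. Chen, Ev\'equoz and Weth \cite{CEW} allowed large incident waves, with a nonlinearity that decays or is compactly supported in space. Radial solutions are studied in \cite{MMP}. For the opposite sign of the nonlinearity, real solutions were found variationally in \cite{EW,Ev}, where far fields are derived for solutions already known to lie in a suitable Lebesgue space.

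\subsection{Estimates for the nonlinear equation}

The main result is the following.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and $p\geq p_*$, and let $u$ solve \eqref{NLH} with $\cP(u)\leq P<\infty$. If $n\geq4$ and $p=p_*$, assume also that $u$ is real valued. Then
\begin{equation}\label{NLST}
\|u\|_{L^q(\R^n)}\leq C(n,p,P).
\end{equation}
\end{theorem}

No smallness, symmetry, decay or radiation condition is assumed, and the finiteness of the left-hand side is part of the conclusion. The solution $u\equiv1$ shows that some hypothesis at infinity is needed. The powers $p>p_*$ are easier, and are included because the same proof applies to them.

For $n=p=3$, Plancherel's theorem for the X-ray transform $X$ turns \eqref{NLST} into
$$
\int_{\bS^2}\big\|(-\Delta)^{1/4}X(|u|^2)(\omega,\cdot)\big\|_{L^2(\omega^\perp)}^2\ud\sigma(\omega)\leq C(P).
$$
The integrand is the quantity computed in \cite[Theorem 1.2]{BV} for linear waves.

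The proof has two parts. The first is an interaction estimate, which comes from a bilinear identity proved by integration by parts (Lemma \ref{lem:identity}).

\begin{theorem}\label{thm:bilinear}
Let $n\geq2$ and $p>1$. Set $\gamma=2$ if $n\geq3$ and $\gamma=4$ if $n=2$. Every solution of \eqref{NLH} satisfies
$$
\int_{\R^n}\int_{\R^n}\frac{|u(x)|^{p+1}|u(y)|^2}{\langle x-y\rangle^{\gamma}}\ud x\ud y\leq C(n,p)\,\cP(u)^2.
$$
\end{theorem}

Hence $u$ is small outside a bounded number of unit balls. The second part shows that, where $u$ is small, its $L^q$ norm is carried by long tubes. On each tube $u$ resolves into two counter-propagating beams, which solve a mass-critical Schr\"odinger system. There we use the theorems of Dodson \cite{D1,D2,D3} and their versions for systems \cite{YZ,CGZ}. The use of such a limit equation follows \cite{KSV}, and the role of antipodal pairs of caps is familiar from \cite{CS,FLS}. Since \eqref{NLH} is elliptic, there is no Cauchy problem from which to build $u$ out of its profiles. We work instead with weak limits alone, and rely on the causality that each beam inherits from the outgoing resolvent.

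The constant in \eqref{NLST} is not explicit. Complex solutions with $n\geq4$ and $p=p_*$ are not covered, and the only missing ingredient is Theorem \ref{thm:NLS} below for two components in those dimensions.

\subsection{Scattering}

Let $\cR_\pm:=(\Delta+1\pm i0)^{-1}$, and write $v\simeq w$ if $\cP(v-w)=0$. Theorem \ref{thm:main} gives asymptotic completeness.

\begin{corollary}\label{cor:complete}
Let $u$ be as in Theorem \ref{thm:main}. There are unique $g_\pm\in L^2(\bS^{n-1})$ such that
$$
u=Eg_-+\cR_+\cN(u)=Eg_++\cR_-\cN(u).
$$
With $\nu=(n-1)\pi/4$, one has
\begin{equation}\label{far}
u\simeq\Big(\frac{2\pi}{|x|}\Big)^{\frac{n-1}2}\Big(e^{i(|x|-\nu)}g_+\big(\tfrac x{|x|}\big)+e^{-i(|x|-\nu)}g_-\big(-\tfrac x{|x|}\big)\Big),
\end{equation}
and $\cP(u)=2(2\pi)^{n-1}\|g_-\|_2^2=2(2\pi)^{n-1}\|g_+\|_2^2$.
\end{corollary}

It also removes the smallness assumption from Guti\'errez's existence theorem. Uniqueness is not claimed.

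\begin{corollary}\label{cor:exist}
Let $n\in\{2,3\}$ and $p\geq p_*$, or $n\geq4$ and $p>p_*$. For every $g\in L^2(\bS^{n-1})$, the set of solutions $u\in L^q(\R^n)$ of \eqref{NLH} with $u=Eg+\cR_+\cN(u)$ is non-empty and compact in $L^q\cap L^\infty$.
\end{corollary}

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects the known results that are used. Section \ref{sec:bilinear} contains the bilinear identity and the proof of Theorem \ref{thm:bilinear}. Limits along tubes are studied in Section \ref{sec:tubes}, and Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. The corollaries are derived in Section \ref{sec:cor}.

\section{Notation and preliminaries}\label{sec:prelim}

Implicit constants may depend on $n$ and $p$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$, $\langle f,g\rangle=\int f\bar g$ and $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\ud x$, so that $E^*f$ is the restriction of $\widehat f$ to the sphere. Note that $\frac1{q'}-\frac1q=\frac2{n+1}$.

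\subsection{The resolvent}
Put $\|v\|_*^2:=\sup_{R\geq1}R^{-1}\int_{B(0,R)}|v|^2$. Then
\begin{equation}\label{res}
\|\cR_\pm f\|_q+\|\cR_\pm f\|_*\lesssim\|f\|_{q'},\qquad \|\cR_\pm h\|_q\lesssim R^{1/2}\|h\|_2,
\end{equation}
where $h$ is supported in a ball of radius $R\geq1$; see \cite{KRS,RV} and \cite[Theorem 1.1]{IS}. Moreover $\cR_\pm:L^a\to L^b$ whenever $\frac1a-\frac1b=\frac2{n+1}$, $a<\frac{2n}{n+1}$ and $b>\frac{2n}{n-1}$; see \cite{Gu} for $n\geq3$ and \cite{Ev} for $n=2$. Real interpolation gives the Lorentz space bound
\begin{equation}\label{lorentz}
\|\cR_\pm f\|_q\lesssim\|f\|_{L^{q',q}}.
\end{equation}
The wave $u=Eg$ satisfies \eqref{far} with $g_\pm=g$ \cite{AH}. For $f\in L^{q'}$ there are $a_\pm\in L^2(\bS^{n-1})$ with
\begin{equation}\label{outgoing}
\cR_\pm f\simeq|x|^{-(n-1)/2}e^{\pm i|x|}a_\pm(x/|x|).
\end{equation}
This is classical for $f\in C_c^\infty$, and extends by density and \eqref{res}.

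\subsection{Tubes}
Let $\cC_K:=\{(y,t)\in\R^{n-1}\times\R:|y|\leq K,\ |t|\leq K^2\}$. A \textit{tube} is a set $\Phi(\cC_1)$, where
\begin{equation}\label{Phi}
\Phi(y,t)=x_0+O(\lambda y,\lambda^2t),\qquad x_0\in\R^n,\quad O\in\mathrm O(n),\quad\lambda>0.
\end{equation}
The sets $\Phi(\cC_K)$ are then tubes as well.

The refined Stein--Tomas inequality \cite[Section 5]{FLS} states that, for some $\theta\in(0,1)$,
\begin{equation}\label{refined}
\|Eg\|_q\lesssim\sup_\varphi|\langle g,\varphi\rangle|^{\theta}\,\|g\|_2^{1-\theta},\qquad\varphi(\xi)=|Q|^{-1/2}1_Q(\xi)\chi_\alpha(\xi)e^{-ix_0\cdot\xi}.
\end{equation}
Here $\{\chi_\alpha\}$ is a fixed finite continuous partition of unity subordinate to small caps, $x_0\in\R^n$, and $Q$ is a dyadic cube in the tangent plane at the centre of the $\alpha$-th cap, lifted to the sphere. We use it in the following form.

\begin{lemma}\label{lem:inverse}
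For each $\varepsilon>0$ there is $c>0$ with the following property. If $\|G\|_{q'}\leq1$ and $\|\widehat G(\mu\,\cdot)\|_{L^2(\bS^{n-1})}\geq\varepsilon$ for some $\mu\in[\frac12,2]$, then $\int_\cT|G|\geq c|\cT|^{1/q}$ for some tube $\cT$.
\end{lemma}

\begin{proof}
By dilation we may take $\mu=1$. Constants in this proof may depend on $\varepsilon$. For $g=E^*G$ we have $\|g\|_2\lesssim1$ and $\|Eg\|_q\geq\varepsilon^2$. So $|\langle G,E\varphi\rangle|\gtrsim1$ for some $\varphi$ as in \eqref{refined}, and the side $\lambda^{-1}$ of $Q$ is $O(1)$. By \eqref{ST}, this lower bound survives a small perturbation of $\varphi$ in $L^2$. We may thus replace $1_Q\chi_\alpha$ by a smooth bump adapted to a cap of radius comparable to $\lambda^{-1}$. For a suitable $\Phi$, stationary phase then gives
$$
|E\varphi(\Phi(y,t))|\lesssim\lambda^{-(n+1)/q}\langle(y,t)\rangle^{-(n-1)/2}.
$$
The last factor lies in $L^q(\R^n)$. Hence the complement of $\cT=\Phi(\cC_K)$ contributes at most half of $|\langle G,E\varphi\rangle|$ for some $K=O(1)$, and the claim follows.
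\end{proof}

\subsection{The paraxial system}
For $\psi_\pm\in\C$ define real numbers $W_\pm$ by
$$
W_\pm\psi_\pm=\frac1{2\pi}\int_0^{2\pi}|\psi_\pm+e^{i\theta}\psi_\mp|^{q-2}(\psi_\pm+e^{i\theta}\psi_\mp)\ud\theta.
$$
The right-hand side vanishes when $\psi_\pm=0$, so by the mean value theorem we may take
\begin{equation}\label{Wbound}
|W_\pm|\lesssim(|\psi_+|+|\psi_-|)^{q-2}.
\end{equation}
Consider, on $\R^{n-1}\times I$ with $I$ an open interval, the system
\begin{equation}\label{NLS}
\pm2i\partial_t\psi_\pm+\Delta_y\psi_\pm=W_\pm\psi_\pm.
\end{equation}
A distributional solution which lies in $L^\infty_tL^2_y$, and in $L^q_{y,t}$ locally in time, is a strong $L^2$ solution by the Strichartz estimates.

\begin{theorem}[\cite{D1,D2,D3,YZ,CGZ}]\label{thm:NLS}
Let $(\psi_+,\psi_-)$ be such a solution, with $\|\psi_\pm\|_{L^\infty_tL^2_y}\leq M$. If $n\in\{2,3\}$, or if $\psi_-=\overline{\psi_+}$, then $\|\psi_\pm\|_{L^q(\R^{n-1}\times I)}\leq C(n,M)$.
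\end{theorem}

Indeed, if $\psi_-=\overline{\psi_+}$ then $W_+=c|\psi_+|^{4/(n-1)}$ with $c>0$, and this is Dodson's theorem. In general
$$
W_\pm=\begin{cases}|\psi_\pm|^2+2|\psi_\mp|^2,&n=3,\\ |\psi_\pm|^4+6|\psi_+\psi_-|^2+3|\psi_\mp|^4,&n=2.\end{cases}
$$
After rescaling time, $(\psi_+,\overline{\psi_-})$ is then a solution, supported on the modes $\{0,1\}$, of the cubic resonant system on $\R^2$ \cite{YZ} or of the quintic resonant system on $\R$ \cite{CGZ}. Those papers prove scattering by showing that the space-time norm is bounded on bounded sets of data, which is the form stated above.

\section{The bilinear identity}\label{sec:bilinear}

In this section $p>1$, and $u$ solves \eqref{NLH} with $\cP=\cP(u)<\infty$. By Kato's inequality, $w=(|u|-1)_+$ satisfies $\Delta w\geq cw^p$, so $w=0$ by \cite[Lemma 2]{Br}. Together with interior estimates, this gives
\begin{equation}\label{bounded}
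|u|\leq1,\qquad|\nabla u|\lesssim1.
\end{equation}
Write $\rho=|u|^2$, $N=|u|^{p+1}\leq\rho$ and $\alpha=\frac12-\frac1{p+1}>0$. The equation gives
\begin{equation}\label{lap}
|\nabla u|^2+N=\rho+\tfrac12\Delta\rho.
\end{equation}
Let $\bA=\Re(\nabla u\otimes\nabla\bar u)$ and
\begin{align*}
s&:=\tfrac12(\rho-|\nabla u|^2)-\tfrac1{p+1}N=\alpha N-\tfrac14\Delta\rho,\\
e&:=\tr\bA+s=\rho+\tfrac14\Delta\rho-(1-\alpha)N.
\end{align*}
The first formula for $s$ shows that $e\geq\alpha\rho$, and that the stress tensor $\bT:=\bA+sI$ is divergence free.

\subsection{Estimates about a point}
The following lemma is in the spirit of the Morrey--Campanato estimates of \cite{PeV}.

\begin{lemma}\label{lem:morrey}
For all $y\in\R^n$ and $R\geq1$,
\begin{gather}
\int_{B(y,R)}\big(|u|^2+|\nabla u|^2\big)\lesssim\cP R,\label{morrey}\\
\int_{\R^n}\Big(\frac{|(x-y)\wedge\nabla u(x)|^2}{\langle x-y\rangle^3}+\frac{N(x)}{\langle x-y\rangle}\Big)\ud x\lesssim\cP.\label{morawetz}
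\end{gather}
\end{lemma}

\begin{proof}
The power is translation invariant, so take $y=0$. Let $\Gamma_R=e^{-|x|^2/2R^2}$ and
$$
m(R)=\frac1R\int\Gamma_R\,\rho,\qquad\Theta(R)=\frac1R\int\Gamma_R\tr\bT.
$$
Then $\limsup_{R\to\infty}m(R)\lesssim\cP$. Since $\tr\bT=|\nabla u|^2+n\alpha N-\frac n4\Delta\rho$, the identity \eqref{lap} gives
$$
c\,m(R)-CR^{-2}m(2R)\leq\Theta(R)\leq Cm(2R),\qquad R\geq1.
$$
Testing $\operatorname{div}\bT=0$ against $x\Gamma_R$ yields $\int\Gamma_R\tr\bT=R^{-2}\int\Gamma_R\,\bT x\cdot x$. Therefore
$$
\Theta'(R)=R^{-4}\int\Gamma_R\big(|x|^2\tr\bT-\bT x\cdot x\big)=D(R)+O\big(R^{-3}m(2R)\big),
$$
where
$$
D(R)=R^{-4}\int\Gamma_R\big(|x\wedge\nabla u|^2+(n-1)\alpha|x|^2N\big)\geq0.
$$
Let $m^*=\sup_{R\geq R_0}m(R)<\infty$. Integrating from any $R\geq R_0$ to infinity, we find
$$
m^*+\int_{R_0}^\infty D(R)\ud R\lesssim\cP+R_0^{-2}m^*.
$$
The last term is absorbed for a large constant $R_0$. The bound on $m^*$ and \eqref{lap} give \eqref{morrey}. Since $\int_{R_0}^\infty R^{-4}\Gamma_R\ud R\gtrsim\langle x\rangle^{-3}$, and $N\leq\rho$ on the unit ball, \eqref{morawetz} follows too.
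\end{proof}

\subsection{The identity}
Fix an even Schwartz function $\phi\geq0$ with $\int\phi=1$, such that $\widehat\phi\geq0$ is supported in the unit ball. For a constant $L\geq1$ set
$$
b(z)=\frac1{L^2+|z|^2},\qquad\mathbf k=\phi*(bz),\qquad\kappa=\operatorname{div}\mathbf k=\phi*\big((n-2)b+2L^2b^2\big).
$$
Let $\xi$ run over the gradients of $\Re u$ and $\Im u$ at $x$, and let $\zeta$ run over those at $y$. With $z=x-y-a$, define
$$
\mathcal Q(x,y):=\sum_{\xi,\zeta}\int_{\R^n}\phi(a)\,b(z)^2\big(L^2|\xi\wedge\zeta|^2+|z\wedge\xi\wedge\zeta|^2\big)\ud a\geq0.
$$

\begin{lemma}\label{lem:identity}
For every real $\chi\in C_c^\infty(\R^n)$,
\begin{multline}\label{identity}
\iint\chi(x)\chi(y)\big(\mathcal Q(x,y)+\kappa(x-y)s(x)e(y)\big)\ud x\ud y\\
=-\iint\chi(y)\,\bT(x)\nabla\chi(x)\cdot\big(e(y)I-\bA(y)\big)\mathbf k(x-y)\ud x\ud y.
\end{multline}
\end{lemma}

\begin{proof}
Write $\bA^\flat=(\tr\bA)I-\bA$, so that $eI-\bA=\bA^\flat+sI$. The matrix $H=\nabla\mathbf k$ is symmetric and even. Since $\bT\nabla\chi=\operatorname{div}(\chi\bT)$, the right-hand side of \eqref{identity} equals
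$$
\iint\chi(x)\chi(y)\tr\big[(\bA+sI)(x)\,(\bA^\flat+sI)(y)\,H(x-y)\big]\ud x\ud y.
$$
Exchange $x$ and $y$ in the term $s(y)\tr[\bA(x)H]$. The three terms containing $s$ then add up to $s(x)e(y)\tr H$. The remaining term, symmetrised in $x$ and $y$, is the sum over $\xi$ and $\zeta$ of
$$
\tfrac12|\zeta|^2H\xi\cdot\xi+\tfrac12|\xi|^2H\zeta\cdot\zeta-(\xi\cdot\zeta)H\xi\cdot\zeta.
$$
With $\nabla(bz)=bI-2b^2z\otimes z$ in place of $H$, this expression is
$$
b|\xi\wedge\zeta|^2-b^2|(z\cdot\xi)\zeta-(z\cdot\zeta)\xi|^2=b^2\big(L^2|\xi\wedge\zeta|^2+|z\wedge\xi\wedge\zeta|^2\big).
$$
Averaging against $\phi$ completes the proof.
\end{proof}

The choice of $\mathbf k$ comes from tomography. Let $n\geq3$, apply the $(n-2)$-plane transform along a subspace $\pi$ to $\chi\bA$, and integrate over $\pi^\perp$ the determinant of the $2\times2$ block acting on $\pi^\perp$. The average over $\pi$ is a bilinear expression with kernel $c|z|^{-4}|z\wedge\xi\wedge\zeta|^2$, and $\mathcal Q$ is a regularisation of this kernel. Compare the term $J_\omega$ in the identity of \cite{PV}, as stated in \cite{BV}, and Serre's work \cite{Se} on determinants of divergence-free tensors.

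\subsection{Proof of Theorem \ref{thm:bilinear}}
Take $\chi=\chi_0(\cdot/R)$ with $R\geq1$, where $0\leq\chi_0\leq1$ is smooth, equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. We have $|\Delta\kappa|\leq CL^{-2}\kappa$, and we fix $L$ so that $|\Delta\kappa|\leq\alpha^2\kappa$.

We first show that the right-hand side of \eqref{identity} is $O(\cP^2)$. It suffices to do so with $b(z)z$ in place of $\mathbf k(x-y)$, where $z=x-y-a$, uniformly in $a$. Let $\varphi$ be $\chi$ or $R\partial_j\chi$. Inserting $s=\alpha N-\frac14\Delta\rho$, integrating by parts and using Lemma \ref{lem:morrey}, we obtain for all $x_0$
$$
\Big|\int\varphi(x)s(x)\,b(x-x_0)(x-x_0)\ud x\Big|\lesssim\int\Big(\frac N{\langle x-x_0\rangle}+\frac\rho{\langle x-x_0\rangle^2}\Big)+\frac1{R^2}\int_{B(0,2R)}\rho\lesssim\cP.
$$
Also $\int_{B(0,2R)}(|\bA|+|s|)\lesssim\cP R$. These two bounds take care of all terms containing $s(x)$ or $s(y)$.

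The remaining integrand is a sum of terms
$$
\chi(y)\,(\xi\cdot\nabla\chi(x))\,b(z)\,(\xi\wedge\zeta)\cdot(z\wedge\zeta).
$$
For $|z|\leq1$ these are $O(R^{-1}|\xi|^2|\zeta|^2)$. For $|z|\geq1$, the inequality $|z||\xi\wedge\zeta|\leq|z\wedge\xi||\zeta|+|z\wedge\zeta||\xi|$ bounds them by a constant times
$$
R^{-1}|z|^{-3}\big(|z\wedge\xi|^2|\zeta|^2+|z\wedge\zeta|^2|\xi|^2\big).
$$
In both regions the integral over $B(0,2R)^2$ is $O(\cP^2)$ by Lemma \ref{lem:morrey}. As $\mathcal Q\geq0$, we conclude that $\langle\chi s,\kappa*(\chi e)\rangle\leq C\cP^2$.

Next put $\rho_\chi=\chi\rho$, $N_\chi=\chi N$ and $r=\frac14[\Delta,\chi]\rho$, so that
$$
\chi s=\alpha N_\chi-\tfrac14\Delta\rho_\chi+r,\qquad\chi e=\rho_\chi+\tfrac14\Delta\rho_\chi-(1-\alpha)N_\chi-r.
$$
By \eqref{morrey} and $\kappa\lesssim\langle z\rangle^{-2}$, each of $\|r\|_1$, $\|\kappa*(\chi e)\|_\infty$ and $\|\Delta\kappa*\rho_\chi\|_\infty$ is $O(\cP)$. Hence
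$$
\alpha\langle N_\chi,\kappa*(\chi e)\rangle+\tfrac{1-\alpha}4\langle N_\chi,\Delta\kappa*\rho_\chi\rangle+\tfrac14\big\langle-\Delta\rho_\chi,\kappa*(1+\tfrac14\Delta)\rho_\chi\big\rangle\leq C\cP^2.
$$
The functions $b$ and $b^2$ are positive superpositions of Gaussians, so $\widehat\kappa\geq0$. As $\widehat\kappa$ is supported in the unit ball, the third term is non-negative. Since $e\geq\alpha\rho$, the first two terms add up to at least $\frac12\alpha^2\langle N_\chi,\kappa*\rho_\chi\rangle$. It remains to note that $\kappa\gtrsim\langle z\rangle^{-\gamma}$ and to let $R\to\infty$. \qed

\section{Limits along tubes}\label{sec:tubes}

From now on $p\geq p_*$, so that $|\cN(u)|\leq|u|^{q-1}$ for solutions. If $n\geq4$ and $p=p_*$, all solutions are taken to be real. We pass to subsequences without relabelling.

A \textit{frame} is a sequence of maps $\Phi_k$ as in \eqref{Phi} with $\lambda_k\to\infty$. We consider sequences
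\begin{equation}\label{setting}
v_k=w_k+\cR_+f_k,\qquad\sup_k\big(\|w_k\|_q+\|f_k\|_{q'}\big)<\infty.
\end{equation}
Given a frame, put
$$
V_k=\lambda_k^{(n-1)/2}v_k\circ\Phi_k,\qquad F_k=\lambda_k^{(n+3)/2}f_k\circ\Phi_k.
$$
These rescalings preserve the $L^q$ and $L^{q'}$ norms respectively. The \textit{profiles} $v_\pm$ and $f_\pm$ are the weak limits, along a subsequence, of $e^{\mp i\lambda_k^2t}V_k$ and $e^{\mp i\lambda_k^2t}F_k$. The profiles $w_\pm$ are defined in the same way as $v_\pm$.

Two frames are \textit{orthogonal} if, for every $K$,
$$
|\Phi_k(\cC_K)\cap\Phi_k'(\cC_K)|=o\big(\max(\lambda_k,\lambda_k')^{n+1}\big).
$$
For finitely many pairwise orthogonal frames $\Phi_k^j$, and either sign,
\begin{equation}\label{bessel}
\sum_j\|w^j_\pm\|_q^q\leq\sup_k\|w_k\|_q^q.
\end{equation}
To see this, test $w_k$ against a sum of functions $\varphi^j\in C_c^\infty$, each modulated and rescaled to its own frame with its $L^{q'}$ norm preserved. The overlap of two supports carries $o(1)$ of the norm of the function with the larger $\lambda_k$. So the sum has $L^{q'}$ norm at most $(\sum_j\|\varphi^j\|_{q'}^{q'})^{1/q'}+o(1)$, and \eqref{bessel} follows by duality.

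\subsection{Extraction of tubes}
The iterative removal of tubes in the next lemma goes back to \cite{Bo,MV}.

\begin{lemma}\label{lem:extract}
Assume \eqref{setting} and $\|v_k\|_\infty\to0$, and let $\delta>0$. Along a subsequence, there are finitely many pairwise orthogonal frames $\Phi_k^j$ and $K<\infty$ such that
$$
\|v_k\|_q^q\leq\|w_k\|_q^q+\delta+\sum_j\int_{\cC_K}\min(|V_k^j|,K)^q.
$$
\end{lemma}

\begin{proof}
We claim that for each $\delta_1>0$ there are $J$ and $\varepsilon>0$ with the following property. If $\|G\|_{q'}\leq1$ and $\|G\|_\infty\leq\varepsilon$, then there are at most $J$ tubes $\cT_j$ and non-empty sets $S_j\subset\cT_j$ such that, with $S=\bigcup_jS_j$,
\begin{equation}\label{claim}
J^{-1}\leq|\cT_j|^{1/q'}|G|\leq J\ \text{ on }S_j,\qquad\|\cR_-(1_{S^c}G)\|_q\leq\delta_1.
\end{equation}

Suppose first that $h\leq|G|\leq2h$ wherever $G\neq0$, and write $h=\ell^{-(n+3)/4}$. Then
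$$
\|G\|_1\leq\ell^{(n-1)/4},\qquad\|G\|_2\lesssim\ell^{-1/2},\qquad\|G\|_q\lesssim\ell^{-1}.
$$
Localise the symbol of $\cR_-$ smoothly to $\frac12\leq|\xi|\leq2$, and decompose the integral in
$$
(1-|\xi|-i0)^{-1}=i\int_0^\infty e^{i\tau(|\xi|-1)}\ud\tau
$$
smoothly into pieces $\tau\sim r$. This writes $\cR_-$ as convolution with an $L^1$ function plus a sum $\sum_r\cR^{(r)}$ over dyadic $r\geq1$. The kernel of $\cR^{(r)}$ is $O(r^{-(n-1)/2})$. Its symbol is supported in the annulus and is $O(r\langle r(|\xi|-1)\rangle^{-2})$.

Let $\beta=\sup_{1/2\leq\mu\leq2}\|\widehat G(\mu\,\cdot)\|_{L^2(\bS^{n-1})}$, which is $O(1)$. In polar coordinates, Plancherel's theorem gives $\|\cR^{(r)}G\|_2\lesssim r^{1/2}\beta$, whilst \eqref{ST} and the Cauchy--Schwarz inequality give $\|\cR^{(r)}G\|_q\lesssim r^{1/2}\|G\|_2$. Interpolating the $L^2$ bound with $\|\cR^{(r)}G\|_\infty\lesssim r^{-(n-1)/2}\|G\|_1$, we get
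$$
\|\cR_-G\|_q\lesssim\ell^{-1}+\sum_r\min\big((r/\ell)^{1/2},\ \beta^{2/q}(\ell/r)^{1/q}\big)\lesssim\ell^{-1}+\beta^{1/q}.
$$
If $\varepsilon$ is small and $\|\cR_-G\|_q>\delta_1$, Lemma \ref{lem:inverse} therefore provides a tube with $\int_\cT|G|\geq c|\cT|^{1/q}$, where $c=c(\delta_1)$. This integral is at most $\min(2h|\cT|,h^{1-q'})$, so $h|\cT|^{1/q'}$ is bounded above and below in terms of $c$. By H\"older's inequality, $\|G\|_{L^{q'}(\cT)}\geq c$. Remove $\cT\cap\{G\neq0\}$ from the support of $G$ and repeat. The process stops after at most $c^{-q'}$ steps, which proves \eqref{claim} in this case.

For general $G$, let $G_m$ be its restriction to $\{2^m\leq|G|<2^{m+1}\}$. The sum $G'$ of those $G_m$ with $\|G_m\|_{q'}\leq\delta_2$ satisfies $\|G'\|_{L^{q',q}}^q\lesssim\delta_2^{q-q'}$. By \eqref{lorentz}, $\|\cR_-G'\|_q\leq\delta_1/2$ if $\delta_2$ is small. At most $\delta_2^{-q'}$ pieces remain, and we apply the previous case to each, with $\delta_1\delta_2^{q'}/2$ in place of $\delta_1$. This proves the claim.

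Apply the claim to a fixed multiple of $G_k=|v_k|^{q-2}v_k$. If $\delta_1$ is small and $k$ is large, then
$$
\int_{S^c}|v_k|^q=\langle w_k,1_{S^c}G_k\rangle+\langle f_k,\cR_-(1_{S^c}G_k)\rangle\leq\|w_k\|_q\Big(\int_{S^c}|v_k|^q\Big)^{1/q'}+\frac\delta q.
$$
Young's inequality gives $\int_{S^c}|v_k|^q\leq\|w_k\|_q^q+\delta$. On $S_j$, $|v_k|$ is comparable to $|\cT_j|^{-1/q}$, uniformly in $k$. Since $\|v_k\|_\infty\to0$, the tubes define finitely many frames along a subsequence, and $V_k^j$ is uniformly bounded on $(\Phi_k^j)^{-1}(S_j)$.

Suppose that two of these frames are not orthogonal. Along a subsequence, $\lambda_k$ and $\lambda_k'$ are comparable, and for some $K$ the convex sets $\Phi_k^{-1}\Phi_k'(\cC_K)$ have bounded volume and meet $\cC_K$ in sets of volume bounded below. They therefore contain balls of a fixed radius inside $\cC_K$, and so are uniformly bounded. We may then discard the second frame and assign its sets to the first, at the cost of increasing $K$. After finitely many such steps the frames are pairwise orthogonal.
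\end{proof}

\subsection{The limit of the equation}

\begin{lemma}\label{lem:paraxial}
Let $u_k$ be solutions with $\cP(u_k)\leq P$, let $\Phi_k$ be a frame and let $I$ be an open interval. Suppose that for each $t_0\in I$ there is $c>0$ such that
$$
\limsup_{k\to\infty}\|u_k\|_{L^q(B(\Phi_k(0,t_0),c\lambda_k^2))}<\infty.
$$
Put $U_k=\lambda_k^{(n-1)/2}u_k\circ\Phi_k$ and $\cN_k=\lambda_k^{(n+3)/2}\cN(u_k)\circ\Phi_k$. Along a subsequence, there are functions $\psi_\pm$ and $W_\pm$ on $\R^{n-1}\times I$ such that
\begin{gather}
U_k-e^{i\lambda_k^2t}\psi_+-e^{-i\lambda_k^2t}\psi_-\to0\quad\text{in }L^2_{\mathrm{loc}},\label{strong}\\
e^{\mp i\lambda_k^2t}\cN_k\rightharpoonup W_\pm\psi_\pm\quad\text{in }L^{q'}_{\mathrm{loc}},\qquad\|W_\pm\|_{L^{(n+1)/2}(\R^{n-1}\times I)}\leq C(P).\label{weakN}
\end{gather}
\end{lemma}

\begin{proof}
Let $\psi_\pm$ be weak limits of $e^{\mp i\lambda_k^2t}U_k$ in $L^q_{\mathrm{loc}}$. They lie in $L^q(\R^{n-1}\times I_0)$ for each compact interval $I_0\subset I$. For large $k$, the set $\Phi_k(\{|y|\leq K\}\times I_0)$ lies in a ball of radius $|I_0|\lambda_k^2$. The rescaling divides $L^2$ norms by $\lambda_k$, so \eqref{morrey} gives $\int_{I_0}\int|\psi_\pm|^2\lesssim P|I_0|$. Thus $\|\psi_\pm\|_{L^\infty_tL^2_y}^2\lesssim P$.

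We prove \eqref{strong} for $t$ near a given $t_0$. Write $\lambda=\lambda_k$, and allow constants to depend on the sequence and on $t_0$. Let $\vartheta$ be a smooth cut-off adapted to the ball in the hypothesis, equal to $1$ on the concentric ball of half the radius. By \eqref{bounded} and \eqref{morrey}, $\tilde u=\vartheta u_k$ satisfies
$$
\|\tilde u\|_2\lesssim\lambda,\qquad(\Delta+1)\tilde u=f+h,\qquad\|f\|_{q'}+\|f\|_2\lesssim1,\qquad\|h\|_2\lesssim\lambda^{-1},
$$
where $f=\vartheta\cN(u_k)$ and $h=[\Delta,\vartheta]u_k$. Fix $K\geq1$, and apply the Stein--Tomas theorem to $f$ on each sphere of radius in $[\frac12,2]$. For large $k$ this gives
$$
\lambda^{-2}\int_{||\xi|-1|\geq K\lambda^{-2}}|\widehat{\tilde u}|^2\lesssim K^{-1}.
$$
In the variables $(\eta,\tau)$ dual to $(y,t)$, the remaining frequencies satisfy
$$
\big||\eta|^2+\lambda^{-2}\tau^2-\lambda^2\big|\leq3K.
$$
Let $\Omega$ be the set of those with $|\eta|\geq K^2$. Its sections at fixed $\tau$ lie in spherical shells of thickness $O(K^{-1})$, so $\Omega$ meets each unit ball in a set of measure $O(K^{-1})$. If $\widehat Z$ is supported in $\Omega$ and $\varphi\in C_c^\infty$, then by the Cauchy--Schwarz inequality
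$$
\|\varphi Z\|_2^2\lesssim\|\widehat\varphi\|_1\,\big\||\widehat\varphi|*1_\Omega\big\|_\infty\|Z\|_2^2\lesssim_\varphi K^{-1}\|Z\|_2^2.
$$
The frequencies that are left lie within distance $O_K(1)$ of $(0,\pm\lambda^2)$. Hence, up to an error $O(K^{-1/2})$ in $L^2_{\mathrm{loc}}$, the rescaling of $\tilde u$ equals $e^{i\lambda^2t}\psi_{+,k}+e^{-i\lambda^2t}\psi_{-,k}$, where the $\psi_{\pm,k}$ are bounded in $L^2$ and have Fourier support in a fixed compact set. These sequences are precompact in $L^2_{\mathrm{loc}}$. Taking weak limits shows that, for $t$ near $t_0$, their limit points are locally within $O(K^{-1/2})$ of $\psi_\pm$. Letting $K\to\infty$ gives \eqref{strong}.

The sequence $\cN_k=|u_k\circ\Phi_k|^{p-p_*}|U_k|^{q-2}U_k$ is bounded in $L^{q'}_{\mathrm{loc}}$. If $p>p_*$, its first factor tends to zero locally in measure, and \eqref{weakN} holds with $W_\pm=0$.

Let $p=p_*$. The convergence \eqref{strong} also holds in $L^{q-1}_{\mathrm{loc}}$, so
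$$
e^{\mp i\lambda^2t}\cN_k-\cN(\psi_\pm+e^{\mp2i\lambda^2t}\psi_\mp)\to0\quad\text{in }L^1_{\mathrm{loc}}.
$$
By the Riemann--Lebesgue lemma, the second term converges weakly to its average over the phase, which is the right-hand side of \eqref{NLS}. In the new variables, \eqref{NLH} reads
$$
(\lambda^{-2}\partial_t^2\pm2i\partial_t+\Delta_y)(e^{\mp i\lambda^2t}U_k)=e^{\mp i\lambda^2t}\cN_k.
$$
Thus $(\psi_+,\psi_-)$ solves \eqref{NLS}, and $\psi_-=\overline{\psi_+}$ if the $u_k$ are real. Since $(q-2)\frac{n+1}2=q$, Theorem \ref{thm:NLS} and \eqref{Wbound} give the bound on $W_\pm$.
\end{proof}

\subsection{The limit of the resolvent}

\begin{lemma}\label{lem:causal}
Assume \eqref{setting}. If the profiles in some frame satisfy $f_\pm=W_\pm v_\pm$ with $\|W_\pm\|_{(n+1)/2}\leq M$, then $\|v_\pm\|_q\leq C(M)\|w_\pm\|_q$.
\end{lemma}

\begin{proof}
After rescaling and conjugation by $e^{\pm i\lambda_k^2t}$, the operator $\cR_+$ has symbol
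$$
m_k(\eta,\tau)=(\mp2\tau-\lambda_k^{-2}\tau^2-|\eta|^2+i0)^{-1}.
$$
Let $\mathcal D_\pm$ be the operator with symbol $(\mp2\tau-|\eta|^2+i0)^{-1}$. Then $\mathcal D_+$ is the retarded, and $\mathcal D_-$ the advanced, Duhamel operator for $\pm2i\partial_t+\Delta_y$.

Take $\varphi$ with $\widehat\varphi\in C_c^\infty$. On the support of $\widehat\varphi$, the denominator of $m_k$ factors as $a_k(\eta,\tau)(\tau-\tau_k(\eta))$, where $a_k\to\mp2$ and $\tau_k\to\mp|\eta|^2/2$ in $C^\infty$. Integrating first in $\tau$, we get
$$
m_k(D)^*\varphi(y,t)=\int e^{i(y\cdot\eta+t\tau_k(\eta))}c_k(\eta,t)\ud\eta,
$$
with $c_k(\cdot,t)$ bounded in $C_c^\infty$, uniformly in $k$ and $t$. These functions converge pointwise to $\mathcal D_\pm^*\varphi$, and they are $O(\langle(y,t)\rangle^{-(n-1)/2})$ by stationary phase. So they converge strongly in $L^q$. We may therefore pass to the weak limit in \eqref{setting}, which gives
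$$
v_\pm=w_\pm+\mathcal D_\pm(W_\pm v_\pm).
$$
By the Strichartz estimates, $\mathcal D_\pm:L^{q'}\to L^q$ has finite norm $C_0$. Divide $\R$ into $O_M(1)$ time intervals on which $W_\pm$ has $L^{(n+1)/2}$ norm at most $(2C_0)^{-1}$. Order them forwards for the sign $+$ and backwards for the sign $-$. The $L^q$ norms $b_i$ of $v_\pm$ over these intervals satisfy
$$
b_i\leq\|w_\pm\|_q+\tfrac12\sum_{j\leq i}b_j,
$$
and the lemma follows by induction on $i$.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{A local estimate}
By a \textit{shell} we mean a set $D=\{R_1\leq|x-x_0|\leq R_2\}$ with $R_2\geq1$, and either $R_1=0$ or $1\leq R_1\leq R_2$. We put $D^*=\{R_1/4\leq|x-x_0|\leq4R_2\}$. The point of the next result is that $A_0$ does not depend on $A$.

\begin{proposition}\label{prop:local}
For each $P$ there is $A_0$ with the following property. For every $A<\infty$ there is $\varepsilon>0$ such that, for all solutions $u$ with $\cP(u)\leq P$ and all shells $D$,
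$$
\int_{D^*}|u|^q\leq A\quad\text{and}\quad\sup_{D^*}|u|\leq\varepsilon\qquad\Longrightarrow\qquad\int_D|u|^q<A_0.
$$
\end{proposition}

\begin{proof}
Let $u_k$ be solutions with $\cP(u_k)\leq P$, and let $D_k$ be shells centred at the origin, with radii $R_1^k$ and $R_2^k$. Suppose that $\int_{D_k^*}|u_k|^q$ is bounded and $\sup_{D_k^*}|u_k|\to0$. It suffices to show that $\liminf_k\int_{D_k}|u_k|^q\leq C(P)$.

Choose smooth radial cut-offs $\chi_k$, equal to $1$ on $D_k$ and supported in $\{R_1^k/2\leq|x|\leq2R_2^k\}$, which are monotone in $|x|$ in each transition region and satisfy $|\nabla^j\chi_k|\lesssim|x|^{-j}$. Since $v_k=\chi_ku_k$ has compact support, \eqref{setting} holds with
$$
f_k=\chi_k\cN(u_k),\qquad w_k=\cR_+\big([\Delta,\chi_k]u_k\big).
$$
There are at most two transition regions. On one of radius $R$, the commutator has $L^2$ norm $O((P/R)^{1/2})$ by \eqref{morrey}. So \eqref{res} gives
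\begin{equation}\label{wbound}
\|w_k\|_q\lesssim P^{1/2}.
\end{equation}

Let $\Phi_k$ be any frame. The function $r_k(t)=|\Phi_k(0,t)|$ attains its minimum at some $t_k$, is monotone on either side of it, and satisfies $r_k(t)\geq\lambda_k^2|t-t_k|$. Along a subsequence we may assume that:
\begin{itemize}
\item $t_k\to t_*\in[-\infty,\infty]$;
\item the two intervals $\{t:\pm(t-t_k)>0,\ R_1^k/3<r_k(t)<3R_2^k\}$ converge to open, possibly empty, intervals $I'$ and $I''$;
\item $\chi_k(\Phi_k(0,t))$ converges pointwise to a function $\chi(t)$, by Helly's theorem.
\end{itemize}
For $t\neq t_*$ we have $|\Phi_k(y,t)|/r_k(t)\to1$. Hence $\chi_k\circ\Phi_k\to\chi(t)$ almost everywhere. Moreover, for almost every $(y,t)$ with $t\notin I'\cup I''$, we have $\chi_k(\Phi_k(y,t))=0$ for large $k$.

If $t_0\in I'\cup I''$, then $B(\Phi_k(0,t_0),r_k(t_0)/4)\subset D_k^*$ for large $k$, and $r_k(t_0)/\lambda_k^2$ is bounded below. So Lemma \ref{lem:paraxial} applies on $I'$ and on $I''$. Extending $\psi_\pm$ and $W_\pm$ by zero, we find that
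$$
v_\pm=\chi\psi_\pm,\qquad f_\pm=W_\pm v_\pm,\qquad\|W_\pm\|_{(n+1)/2}\leq C(P),
$$
and that $V_k-e^{i\lambda_k^2t}v_+-e^{-i\lambda_k^2t}v_-\to0$ locally in measure. By Lemma \ref{lem:causal}, for every $K$,
\begin{equation}\label{oneframe}
\limsup_k\int_{\cC_K}\min(|V_k|,K)^q\leq\big\||v_+|+|v_-|\big\|_q^q\leq C(P)\big(\|w_+\|_q^q+\|w_-\|_q^q\big).
\end{equation}

Finally, apply Lemma \ref{lem:extract} with $\delta=1$, and use \eqref{oneframe} in each of the resulting frames. By \eqref{bessel} and \eqref{wbound}, the sum is bounded independently of the number of frames. Thus $\liminf_k\|v_k\|_q^q\leq C(P)$.
\end{proof}

\subsection{From local to global}
Take $A_0\geq|B(0,1)|$ as in Proposition \ref{prop:local}. Let $\varepsilon$ correspond to $A=C_nA_0$, where $C_n$ is a large dimensional constant. By \eqref{bounded}, $|u|\geq\varepsilon/2$ on a ball of radius $c\varepsilon$ about any point where $|u|\geq\varepsilon$. Theorem \ref{thm:bilinear} therefore bounds the size of any $1$-separated subset of $\{|u|\geq\varepsilon\}$. So there are points $x_1,\dots,x_m$, with $1\leq m\leq C(P)$, such that
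$$
|u(x)|\leq\varepsilon\quad\text{whenever}\quad d(x):=\min_i|x-x_i|\geq1.
$$
We may assume that $\int|u|^q>A_0$, the value $+\infty$ being allowed.

We first claim that
\begin{equation}\label{whitney}
\int_{B(x,d(x)/20)}|u|^q\leq A_0\qquad\text{for all }x\in\R^n.
\end{equation}
Let $r(x)\geq1$ be the least radius with $\int_{B(x,r(x))}|u|^q=A_0$, and let $d_R=\min(d,R)$. If \eqref{whitney} fails, then $\theta=\inf_xr(x)/d_R(x)$ lies in $(0,\frac1{20})$ for some large $R$. Choose $x$ with $r(x)/d_R(x)\leq\min(2\theta,\frac1{20})$. For $|y-x|\leq4r(x)$ we have
$$
d_R(y)\geq\tfrac45d_R(x)\geq1,\qquad r(y)\geq\theta d_R(y)\geq\tfrac25r(x).
$$
Thus $|u|\leq\varepsilon$ on $B(x,4r(x))$, and a covering argument bounds the integral of $|u|^q$ over this ball by $C_nA_0$. Proposition \ref{prop:local} gives $\int_{B(x,r(x))}|u|^q<A_0$, a contradiction.

Now fix $i$. Call a radius $R$ \textit{bad} if $R\leq8$, or if $R/8\leq|x_j-x_i|\leq8R$ for some $j\neq i$. The other radii form at most $m$ intervals. Let $[R_1,R_2]$ be contained in one of them, and let $D$ be the corresponding shell about $x_i$. On $D^*$ we have $d(x)\geq|x-x_i|/2\geq1$. Hence $|u|\leq\varepsilon$ there, and \eqref{whitney} gives
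$$
\int_{D^*\setminus D}|u|^q\leq(C_n-1)A_0.
$$
By Proposition \ref{prop:local}, $\int_D|u|^q$ cannot equal $A_0$. It vanishes when $R_2=R_1$ and is continuous in $R_2$, so it is always smaller than $A_0$. The points for which $|x-x_i|$ is not bad therefore contribute at most $mA_0$ to $\int|u|^q$.

The points for which $|x-x_i|$ is bad and equal to $d(x)$ are covered by the ball $\{|x-x_i|\leq8\}$ and $O(m)$ balls as in \eqref{whitney}. Summing over $i$, we obtain
$$
\int_{\R^n}|u|^q\lesssim m^2A_0\leq C(P).
$$
This completes the proof of Theorem \ref{thm:main}. \qed

\section{Corollaries}\label{sec:cor}

\subsection{Proof of Corollary \ref{cor:complete}}
By Theorem \ref{thm:main}, $f=\cN(u)\in L^{q'}$. By \eqref{res}, $u-\cR_\pm f$ is a solution of the linear equation with finite power, so it equals $Eg_\mp$ for a unique $g_\mp\in L^2$. By \eqref{outgoing},
$$
u\simeq|x|^{-(n-1)/2}\big(e^{i|x|}a_+(x/|x|)+e^{-i|x|}a_-(x/|x|)\big)
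$$
for some $a_\pm\in L^2$. The right-hand side has power $\|a_+\|_2^2+\|a_-\|_2^2$, so these amplitudes are unique. The representation with $\cR_+$ identifies $a_-$, and the one with $\cR_-$ identifies $a_+$. This gives \eqref{far}.

It remains to show that $\|g_+\|_2=\|g_-\|_2$. We have $\cR_+-\cR_-=-ic_nEE^*$ with $c_n=\pi(2\pi)^{-n}$, so $g_+=g_--ic_nE^*f$. Since $u\bar f$ is real,
$$
0=\Im\langle u,f\rangle=\Im\langle g_-,E^*f\rangle-\tfrac{c_n}2\|E^*f\|_2^2=\tfrac1{2c_n}\big(\|g_-\|_2^2-\|g_+\|_2^2\big).
$$
The formula for $\cP(u)$ follows. \qed

\subsection{Proof of Corollary \ref{cor:exist}}
Regard $Y=L^q\cap C_0(\R^n)$ as a real Banach space. It contains $Eg$. By \eqref{res} and interior estimates, $\cR_+$ maps $L^{q'}\cap L^\infty$ boundedly into $L^q\cap W^{1,\infty}\subset Y$. The map $u\mapsto\cN'(u)$ is continuous from $Y$ to $L^{(n+1)/2}\cap C_0$. Hence $\mathcal K(u):=\cR_+\cN(u)$ is a $C^1$ map of $Y$.

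Its derivative $v\mapsto\cR_+(\cN'(u)v)$ is compact. Indeed, by approximation we may assume that $\cN'(u)$ has compact support. The image of the unit ball is then equicontinuous and uniformly $O(\langle x\rangle^{-(n-1)/2})$.

We claim that
$$
\Sigma:=\{(\mu,u)\in[0,1]\times Y:u=\mu Eg+\mathcal K(u)\}
$$
is compact. If $(\mu,u)\in\Sigma$, then $u$ is a solution with finite power, and Corollary \ref{cor:complete} gives $\cP(u)=\cP(\mu Eg)$. So $\Sigma$ is bounded in $L^q$ by Theorem \ref{thm:main}. Also, by \eqref{morrey}, $u=0$ is the only fixed point of $\mathcal K$.

Let $(\mu_k,u_k)\in\Sigma$. By \eqref{bounded} we may assume that $\mu_k\to\mu$ and $u_k\to u$ locally uniformly. Then $\cN(u_k)\rightharpoonup\cN(u)$ in $L^{q'}$, so $(\mu,u)\in\Sigma$. In the same way, if $|x_k|\to\infty$ then every local limit of $u_k(\cdot+x_k)$ is a fixed point of $\mathcal K$, and so vanishes. It follows that $v_k=u_k-u$ tends to zero uniformly.

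Now \eqref{setting} holds with
$$
w_k=(\mu_k-\mu)Eg\to0\ \text{ in }L^q,\qquad f_k=\cN(u_k)-\cN(u).
$$
In any frame, the rescalings of the fixed functions $u$ and $\cN(u)$ tend to zero weakly and in measure. Lemma \ref{lem:paraxial} with $I=\R$ therefore gives $v_\pm=\psi_\pm$ and $f_\pm=W_\pm v_\pm$. By Lemma \ref{lem:causal}, $v_\pm=0$, so $V_k\to0$ locally in measure by \eqref{strong}. Lemma \ref{lem:extract} then yields $\liminf_k\|v_k\|_q^q\leq\delta$ for every $\delta>0$. This proves the claim.

Being $C^1$ with compact derivative, $\mathcal K$ is locally the sum of a compact affine map and a strict contraction. Since $\Sigma$ is compact, Nussbaum's fixed point index \cite{Nu} of $u\mapsto\mu Eg+\mathcal K(u)$ is defined and independent of $\mu\in[0,1]$. For $\mu=0$ the only fixed point is $0$ and $\mathcal K'(0)=0$, so the index equals $1$. Hence there is a fixed point for $\mu=1$. By \eqref{bounded}, every solution in $L^q$ belongs to $Y$, so the set in the statement is the section of $\Sigma$ at $\mu=1$. \qed

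\end{document}
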